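\documentclass[12pt]{amsart}
\usepackage{enumerate, amssymb, mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}
\title{Quasispheres and quasiballs in space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30C65; Secondary 30L10, 57N45}
\keywords{Quasisphere, quasiball, quasiconformal extension, bi-Lipschitz extension, quasihyperbolic metric.}

\begin{abstract}
We prove that a sphere of codimension one in $\Sp^n$, $n\ge 3$, $n\neq 4$, can be flattened by a quasiconformal deformation of $\Sp^n$ if and only if it has a quasisymmetric parametrization and its complement is simply connected uniformly at all scales. Quasisymmetric $2$-spheres have an intrinsic description, so this gives the three-dimensional counterpart of Ahlfors' theorem on quasidisks. The same condition decides which bi-Lipschitz embeddings of the sphere have bi-Lipschitz extensions. We also characterize the quasiconformal images of the unit ball.
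\end{abstract}

\maketitle

\section{Introduction and Overview}
When can one set be carried onto another by a deformation of the ambient space with controlled distortion? Iwaniec, Onninen and Zhu~\cite{IOZ} ask which boundary singularities keep a planar domain from being deformed onto a disk, and they find how much distortion is needed to remove a cusp. They start from Ahlfors' theorem, which settles the case of bounded distortion in the plane. In space even that case has remained open since the work of Gehring and V\"ais\"al\"a~\cite{GV}, and it is the subject of this paper.

Throughout, $n\ge 3$. The sphere $\Sp^n=\R^n\cup\{\infty\}$ carries the chordal metric, and $\Sp^{n-1}=\R^{n-1}\cup\{\infty\}$ is its equator.

\subsection{Quasiconformal and quasisymmetric mappings}
A homeomorphism $F$ of class $\mathscr W^{1,n}_{\rm loc}$ between domains in $\Sp^n$ is \emph{quasiconformal} if $|DF|^n\le K|J_F|$ almost everywhere, for some constant $K$. The corresponding notion for sets without interior is metric.

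\begin{definition}
An embedding $\varphi$ between metric spaces is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
\[
\frac{|\varphi(x)-\varphi(a)|}{|\varphi(x)-\varphi(b)|}\le \eta\left(\frac{|x-a|}{|x-b|}\right)
\qquad\text{for all distinct } x,a,b .
\]
\end{definition}

Quasiconformal self-maps of $\Sp^n$ are quasisymmetric. See \cite{He, V1, V2} for the basic theory.

\subsection{Quasidisks and quasispheres}
A \emph{quasidisk} is the image of a disk under a quasiconformal self-map of the plane.

\begin{theorem}[Ahlfors \cite{Ah}]
A bounded Jordan domain is a quasidisk if and only if, for some constant $c$, any two boundary points $a,b$ are joined by a boundary arc of diameter at most $c\,|a-b|$.
\end{theorem}

A \emph{quasisphere} is the image of $\Sp^{n-1}$ under a quasiconformal self-map of $\Sp^n$. A topological sphere $\Sigma$ may fail to be one for two different reasons. First, it may have no quasisymmetric parametrization, as happens for the product of a snowflake curve with a line~\cite{Tu}. Second, it may be badly placed: Gehring~\cite{Ge} showed that the wild Fox--Artin sphere can be realized with a quasisymmetric parametrization. Nothing of the second kind occurs in the plane.

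For $n=3$ the first obstruction is understood. Bonk and Kleiner~\cite{BK} gave necessary and sufficient intrinsic conditions for a metric $2$-sphere to be quasisymmetric to $\Sp^2$. The second has been overcome for spheres which already have a quasiconformal collar~\cite{Ge}, and for particular families of surfaces~\cite{DT, Me, VW}.

\subsection{The filling condition}
We show that the second obstruction is detected by loops. Let $\X$ be a proper open subset of $\Sp^n$ or of $\R^n$, with the chordal or the Euclidean metric respectively. The \emph{relative size} of a set $A\subset\X$ is
\[
\Delta(A)=\frac{\diam A}{\dist(A,\partial \X)}\, .
\]

\begin{definition}
The set $\X$ satisfies the \emph{filling condition} if for every $\lambda<\infty$ there is $\Lambda<\infty$ such that each loop in $\X$ of relative size at most $\lambda$ bounds a singular disk in $\X$ of relative size at most $\Lambda$.
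\end{definition}

A \emph{blow-up} of an embedding $\varphi\colon\Sp^{n-1}\to\Sp^n$ is an embedding which is a uniform limit of maps $T_j\circ\varphi\circ S_j$. Here $S_j$ and $T_j$ are M\"obius transformations of $\Sp^{n-1}$ and $\Sp^n$.

\begin{theorem}\label{thm:sphere}
Let $n\neq4$, let $\varphi\colon\Sp^{n-1}\to\Sp^n$ be a quasisymmetric embedding, and let $\Sigma$ be its image. The following are equivalent.
\begin{enumerate}[\rm (a)]
\item $\varphi$ extends to a quasiconformal homeomorphism of $\Sp^n$.
\item $\Sigma$ is a quasisphere.
\item $\Sp^n\setminus\Sigma$ satisfies the filling condition.
\item For every blow-up of $\varphi$, both complementary domains of its image are simply connected.
\end{enumerate}
If these conditions hold and $\varphi$ is bi-Lipschitz, then $\varphi$ extends to a bi-Lipschitz homeomorphism of $\Sp^n$.
\end{theorem}

Thus, for $n\ne4$:
\begin{center}
\emph{The quasispheres are exactly the quasisymmetric images of $\,\Sp^{n-1}$\\ whose complement satisfies the filling condition.}
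\end{center}
This is a quasiconformal version of Bing's theorem~\cite{Bi} that a surface in $\R^3$ is tame when its complement is uniformly locally simply connected.

For $n=3$, Theorem~\ref{thm:sphere} and \cite[\S11]{BK} together characterize quasispheres with no reference to a parametrization. The criterion is especially simple when $\Sigma$ is \emph{$2$-regular}, meaning that its balls of radius $r\le\diam\Sigma$ have Hausdorff $2$-measure comparable to $r^2$. Call $\Sigma$ \emph{linearly locally contractible} if, for some $c\ge1$, each ball of $\Sigma$ of radius $r\le c^{-1}\diam\Sigma$ is contractible in the concentric ball of radius $cr$. For curves this is Ahlfors' condition.

\begin{theorem}\label{thm:regular}
A $2$-regular topological $2$-sphere in $\Sp^3$ is a quasisphere if and only if it is linearly locally contractible and its complement satisfies the filling condition.
\end{theorem}

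\subsection{Quasiballs}
A domain $\X\subsetneq\R^n$ is a \emph{quasiball} if it is a quasiconformal image of the unit ball. Its boundary need not be a sphere, so a criterion has to look at $\X$ from inside. Write $d(u)=\dist(u,\partial\X)$ and let $k$ be the \emph{quasihyperbolic metric}, with length element $|\mathrm du|/d(u)$. On the half-space $\HH=\R^{n-1}\times(0,\infty)$ this is the hyperbolic metric, which we denote by $\rho$.

\begin{definition}
The domain $\X$ is \emph{uniformly contractible} if for every $r$ there is $R=R(r)$ such that each quasihyperbolic ball $B_k(u,r)$ is contractible in $B_k(u,R)$.
\end{definition}

A map $q\colon\HH\to\X$, not necessarily continuous, is an \emph{$M$-quasi-isometry} if every point of $\X$ is within $k$-distance $M$ of its image and
\[
M^{-1}\rho(z,z')-M\le k(q(z),q(z'))\le M\rho(z,z')+M .
\]

\begin{theorem}\label{thm:ball}
Let $n\neq4$. For a domain $\X\subsetneq\R^n$ the following are equivalent.
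\begin{enumerate}[\rm (a)]
\item $\X$ is a quasiball.
\item $\X$ is uniformly contractible and $(\X,k)$ is quasi-isometric to $\HH$.
\item $\X$ is uniformly contractible, $(\X,k)$ is Gromov hyperbolic, and its Gromov boundary, with a visual metric, is quasisymmetric to $\Sp^{n-1}$.
\end{enumerate}
When $n=3$, uniform contractibility may be replaced by the filling condition in {\rm (b)} and {\rm (c)}.
\end{theorem}

Gromov hyperbolic domains and their boundaries are studied in~\cite{BHK}, and Balogh and Buckley~\cite{BB} characterized these domains geometrically.

\subsection{The main result}
The preceding theorems follow from one rigidity statement.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $n\ge3$, $n\neq4$. Let $\X\subsetneq\R^n$ be a uniformly contractible domain and $q\colon\HH\to\X$ an $M$-quasi-isometry. Then there is a homeomorphism $F$ of $\,\HH$ onto $\X$ such that, for all $z,z'\in\HH$,
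\[
C^{-1}\rho(z,z')\le k(F(z),F(z'))\le C\rho(z,z'),\qquad k(F(z),q(z))\le C .
\]
In particular, $F$ is quasiconformal. The constant $C$ depends only on $n$, $M$ and the function $R(\cdot)$.
\end{theorem}

To prove it we cut $\HH$ into cells so large that bounded hyperbolic errors become small in the coordinates of a cell. Over each cell, a theorem of controlled topology replaces $q$ by an embedding. Up to similarities, finitely many embeddings serve all the cells, and they can be glued in $2^n$ steps.

The gluing scheme, with its finitely many colours and models, comes from Carleson~\cite{Ca} and Tukia and V\"ais\"al\"a~\cite{TV2}. Turning bounded control into fine control by a radial compression is a known device, see~\cite{FW}. For $n\ge5$, surgery theory gives related rigidity theorems for manifolds of bounded geometry~\cite{At, GTY}. Conditions of filling type appear in the higher order uniformity of Alestalo~\cite{Al} and of Heinonen and Yang~\cite{HY}. Hamilton~\cite{Ha} announced reflection and mapping theorems in $\R^3$ for spheres that are flat uniformly at all scales, and the idea of testing all blow-ups should be credited to him. We know of no published proofs of those announcements and do not use them.

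Our constants are not effective, and we leave the case $n=4$ open. For $n\ge5$ we do not address the intrinsic problem of recognizing quasisymmetric images of $\Sp^{n-1}$.

\section{Preliminaries}

For a domain $\X\subsetneq\R^n$ the space $(\X,k)$ is proper and geodesic, and
\begin{equation}\label{eq:j}
k(u,u')\ge\log\left(1+\frac{|u-u'|}{\min\{d(u),d(u')\}}\right),
\end{equation}
see~\cite{GO}. We say that two quantities \emph{control each other} if an upper bound for either one gives an upper bound for the other.

\begin{lemma}\label{lem:size}
For connected subsets of a domain $\X\subsetneq\R^n$, relative size and quasihyperbolic diameter control each other.
\end{lemma}

\begin{proof}
If $A$ has $k$-diameter $r$, then $\Delta(A)\le2(e^r-1)$ by~\eqref{eq:j}. If $\Delta(A)\le\lambda$, then $A$ is covered by at most $C(n,\lambda)$ open balls centered in $A$ of radius $\frac12\dist(A,\partial\X)$. Each has $k$-diameter at most $2$, and their union is connected.
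\end{proof}

So the filling condition says that for each $r$ there is $R$ such that loops in $B_k(u,r)$ contract in $B_k(u,R)$.

\begin{lemma}\label{lem:inv}
Let $\Sigma\subset\Sp^n$ be a topological $(n-1)$-sphere. The filling condition for $\Sp^n\setminus\Sigma$ is preserved by quasiconformal self-maps of $\Sp^n$. If $\infty\in\Sigma$, its chordal and Euclidean forms are equivalent.
\end{lemma}

\begin{proof}
Let $\Delta^*(A)$ be the supremum of the cross-ratios
\[
\frac{|u-v|\,|a-b|}{|u-a|\,|v-b|},\qquad u,v\in A,\quad a,b\in\Sigma .
\]
It is the same in both metrics. The triangle inequality gives $\Delta^*\le2\Delta+\Delta^2$. In the Euclidean case the choice $b=\infty$ gives $\Delta\le2\Delta^*$. In the chordal case a choice of $b$ with $|a-b|\ge\frac12\diam\Sigma$ gives $\Delta\le8\Delta^*/\diam\Sigma$. Thus $\Delta$ and $\Delta^*$ control each other. Finally, quasiconformal self-maps of $\Sp^n$ take bounded cross-ratios to bounded cross-ratios~\cite{V2}.
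\end{proof}

We quote three theorems from geometric topology. Let $\mathscr B$ be an open cover of $\R^n$. A proper continuous map $p\colon\X\to\R^n$ is a \emph{$\mathscr B$-equivalence} if it has a homotopy inverse $p'$ with the following control. Each track of the homotopy $p\circ p'\simeq\id$ lies in a member of $\mathscr B$, and so does the image under $p$ of each track of the homotopy $p'\circ p\simeq\id$.

The first result is a special case of the $\alpha$-approximation theorem. It is due to Chapman and Ferry~\cite{CF} for $n\ge5$. For $n=3$ it is due to Jakobsche~\cite{Ja}, whose proviso about fake $3$-cells has been removed by the proof of the Poincar\'e conjecture.

\begin{lemma}\label{lem:alpha}
Let $n\neq4$. For every $\varepsilon>0$ there is an open cover $\mathscr B$ of $\R^n$ with the following property. If $\X\subset\R^n$ is a domain and $p\colon\X\to\R^n$ is a $\mathscr B$-equivalence, then some homeomorphism $h$ of $\X$ onto $\R^n$ satisfies $|h-p|<\varepsilon$.
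\end{lemma}

The second is a standard form of the deformation theorem of Edwards and Kirby~\cite[Theorem 5.1]{EK}.

\begin{lemma}\label{lem:EK}
Let $U\subset\R^n$ be open, $K\subset U$ compact and $\varepsilon>0$. There is $\delta=\delta(U,K,\varepsilon)>0$ such that every embedding $e\colon U\to\R^n$ with $|e-\id|\le\delta$ agrees on $K$ with a homeomorphism $\hat e$ of $\R^n$ satisfying $|\hat e-\id|\le\varepsilon$.
\end{lemma}

The third is the approximation theorem of Tukia and V\"ais\"al\"a~\cite[Theorem 7.12]{TV1}, which rests on the work of Sullivan.

\begin{lemma}\label{lem:TV}
Let $n\neq4$, and let $F_*$ be a homeomorphism between proper subdomains of $\R^n$. Suppose that $F_*$ and $F_*^{-1}$ are uniformly continuous in the quasihyperbolic metrics. Then there is a homeomorphism $F$ between the same domains which is bi-Lipschitz in these metrics and satisfies $k(F,F_*)\le1$. Its bi-Lipschitz constant depends only on $n$ and the two moduli of continuity.
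\end{lemma}

\section{Uniform contractibility}

In this section we see why only loops have to be tested in Theorem~\ref{thm:sphere}. The first lemma is the familiar local form of the Hurewicz theorem.

\begin{lemma}\label{lem:hur}
Let $\X\subsetneq\R^n$ be a domain. Suppose that for every $r$ there is $R$ such that all inclusions $B_k(u,r)\subset B_k(u,R)$ are trivial on $\pi_1$ and on $H_j$ for $j\ge2$. Then $\X$ is uniformly contractible.
\end{lemma}

\begin{proof}
Write $B_r=B_k(u,r)$; these sets are open and connected. Let $(P_j)$ be the statement that for each $r$ there is $R$, independent of $u$, such that $B_r\subset B_R$ is trivial on $\pi_1,\dots,\pi_j$. We know $(P_1)$.

Assume $(P_{j-1})$, where $j\ge2$. Given $r$, choose $r'$ so that $B_r\subset B_{r'}$ is trivial on $H_j$. Triangulate $B_{r'}$ and attach to it the cone over its $(j-1)$-skeleton. The resulting complex $Y$ is $(j-1)$-connected, so $\pi_j(Y)=H_j(Y)$. Hence $B_r\subset Y$ is trivial on $\pi_j$. By $(P_{j-1})$, the inclusion of $B_{r'}$ in $\X$ extends, one dimension at a time, to a map of $Y$ into $B_R$ with $R$ independent of $u$. This proves $(P_j)$.

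Finally, $(P_n)$ allows us to extend the inclusion of $B_r$ in the same way over the cone on all of $B_r$.
\end{proof}

Now let $\varphi\colon\R^{n-1}\to\R^n$ be $\eta$-quasisymmetric. Setting $\varphi(\infty)=\infty$ makes it an embedding of $\Sp^{n-1}$. Let $\Sigma=\varphi(\R^{n-1})$ and let $\X$ be one of the two components of $\R^n\setminus\Sigma$. For $a\in\Sigma$, $r>0$ and $\lambda>1$ put
\[
\A(a,r,\lambda)=\{u\in\X\colon |u-a|<\lambda r,\ \ d(u)>r/\lambda\}.
\]
The next lemma is a quantitative form of Alexander duality, in the spirit of~\cite{V3}.

\begin{lemma}\label{lem:dual}
The following hold with constants independent of $a$ and $r$.
\begin{enumerate}[\rm (i)]
\item There is $\lambda_0$ such that $\A(a,r,\lambda_0)\neq\emptyset$.
\item For each $\lambda$ there is $\Lambda$ such that the inclusion $\A(a,r,\lambda)\subset\A(a,r,\Lambda)$ is trivial on reduced homology.
\item If $\varphi$ satisfies condition {\rm (d)} of Theorem~\ref{thm:sphere}, then $\Lambda$ can be chosen so that loops in $\A(a,r,\lambda)$ contract in $\A(a,r,\Lambda)$.
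\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that one of the statements fails along a sequence $(a_j,r_j)$, with $\lambda_0=j$ or $\Lambda=j$. Composing $\varphi$ with similarities on both sides, we obtain $\eta$-quasisymmetric maps $\varphi_j$ for which $a_j=\varphi_j(0)=0$ and $r_j=|\varphi_j(\mathbf e_1)|=1$. Denote the corresponding sets by $\Sigma_j$, $\X_j$ and $\A_j(\lambda)$, and the other complementary domain by $\Y_j$.

A subsequence converges locally uniformly to a quasisymmetric embedding $\varphi_\infty$, see~\cite[Chapter 10]{He}. Since $|\varphi_j(x)|\ge1/\eta(1/|x|)$, the convergence is uniform in the chordal metric. In particular, $\varphi_\infty$ is a blow-up of $\varphi$.

Choose points $u,v$ on different sides of $\Sigma_\infty$. By Alexander duality, $\varphi_\infty\colon\Sp^{n-1}\to\Sp^n\setminus\{u,v\}$ is homologically nontrivial. For large $j$ the map $\varphi_j$ is homotopic to it, so $\Sigma_j$ also separates $u$ from $v$. Moreover, a compact connected set which misses $\Sigma_\infty$ misses $\Sigma_j$ for large $j$. After passing to a subsequence, we may therefore label the sides of $\Sigma_\infty$ so that each compact subset of $\X_\infty$ eventually lies in $\X_j$, and each compact subset of $\Y_\infty$ eventually lies in $\Y_j$. This has two consequences.
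\begin{itemize}
\item For each compact $K'\subset\X_\infty$ there is $\Lambda$ such that $K'\subset\A_j(\Lambda)$ for large $j$.
\item For each $\lambda$ there is a compact connected polyhedron $K\subset\X_\infty$ such that $\A_j(\lambda)\subset\A_\infty(2\lambda)\subset K$ for large $j$.
\end{itemize}
The first contradicts the failure of (i). By Alexander duality $\X_\infty$ is acyclic, and the homology of $K$ is finitely generated. Hence $K\subset K'$ is trivial on reduced homology for some compact $K'\subset\X_\infty$. This contradicts the failure of (ii). Under condition (d) the domain $\X_\infty$ is simply connected, and the same argument applies to the finitely generated group $\pi_1(K)$.
\end{proof}

\section{Proof of Theorems \ref{thm:sphere} and \ref{thm:regular}}

In this section and the next we assume Theorem~\ref{thm:main}. Its proof, in Section~\ref{sec:main}, does not depend on them.

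\subsection{The necessity part}
Clearly (a) implies (b). A loop in a Euclidean half-space has the same relative size as its convex hull, so $\R^n\setminus\R^{n-1}$ satisfies the filling condition. By Lemma~\ref{lem:inv}, (b) implies (c).

Suppose that $F$ is a quasiconformal extension of $\varphi$ and that $T_j\circ\varphi\circ S_j$ converges to an embedding. Extend each $S_j$ to a M\"obius transformation of $\Sp^n$. The maps $T_j\circ F\circ S_j$ are uniformly quasiconformal and converge to distinct limits at three points. A subsequence therefore converges to a homeomorphism of $\Sp^n$ which extends the blow-up \cite[\S\S 19--21]{V1}. Thus (a) implies (d).

\subsection{The extension part}
Assume (c) or (d). After a rotation, $\varphi(\infty)=\infty$. Then $\varphi\colon\R^{n-1}\to\R^n$ is quasisymmetric in the Euclidean metric~\cite{V2}. Let $\X$ be either complementary domain.

By~\eqref{eq:j}, a ball $B_k(u,r)$ lies in $\A(a,d(u),e^r+1)$, where $a\in\Sigma$ is nearest to $u$. By Lemma~\ref{lem:size}, the component of $\A(a,d(u),\Lambda)$ containing $u$ lies in $B_k(u,R)$, where $R$ depends only on $n$ and $\Lambda$. Lemma~\ref{lem:dual}\,(ii) therefore gives the homological hypothesis of Lemma~\ref{lem:hur}. The hypothesis on $\pi_1$ follows from (c) by Lemmas~\ref{lem:size} and~\ref{lem:inv}, or from (d) by Lemma~\ref{lem:dual}\,(iii). Hence $\X$ is uniformly contractible.

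Next we construct a quasi-isometry. For $z=(x,y)\in\HH$ put
\[
r(z)=|\varphi(x+y\mathbf e_1)-\varphi(x)|,
\]
and choose a point $q(z)\in\A(\varphi(x),r(z),\lambda_0)$. Given a second point $z'=(x',y')$, let $S=\{x,\,x+y\mathbf e_1,\,x',\,x'+y'\mathbf e_1\}$. We claim that the four quantities
\[
\rho(z,z'),\qquad \frac{\diam S}{\min\{y,y'\}},\qquad
\frac{\diam\varphi(S)}{\min\{r(z),r(z')\}},\qquad k(q(z),q(z'))
\]
control each other. For the first two this is elementary. For the middle two it follows from the quasisymmetry of $\varphi$ and $\varphi^{-1}$. If the third is bounded, then $q(z)$ and $q(z')$ both lie in $\A(\varphi(x),r(z),\lambda)$ with $\lambda$ bounded. Lemma~\ref{lem:dual}\,(ii) in degree zero and Lemma~\ref{lem:size} then bound the fourth. The converse follows from~\eqref{eq:j}, since $d(q(z))$ and $|q(z)-\varphi(x)|$ are comparable to $r(z)$.

Given $u\in\X$, let $\varphi(x)$ be a point of $\Sigma$ nearest to $u$, and choose $y$ with $r(x,y)=d(u)$. The same two lemmas bound $k(u,q(x,y))$. Thus $q$ is a coarse equivalence. Both spaces are geodesic, so $q$ is a quasi-isometry.

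Theorem~\ref{thm:main} gives a quasiconformal map $F$ of $\HH$ onto $\X$ at bounded distance from $q$. By~\eqref{eq:j},
\begin{equation}\label{eq:bdry}
C^{-1}r(z)\le d(F(z))\le|F(z)-\varphi(x)|\le C\,r(z).
\end{equation}
So $F$ extends continuously to $\R^{n-1}$, with boundary values $\varphi$. Map the lower half-space onto the other complementary domain in the same way. The result is a continuous bijection of $\R^n$, hence a homeomorphism. It is quasiconformal off a hyperplane, and therefore everywhere \cite[Theorem 35.1]{V1}. This proves (a).

Suppose finally that $\varphi$ is bi-Lipschitz. For a map fixing $\infty$ this has the same meaning in the chordal and Euclidean metrics, because in either case $1+|\varphi(x)|$ is comparable to $1+|x|$. Now $r(z)$ is comparable to $y$. By~\eqref{eq:bdry} and the quasihyperbolic bi-Lipschitz bound, $F$ is locally bi-Lipschitz off $\R^{n-1}$, with a uniform constant. To estimate $F^{-1}$ between two points, cut the segment joining them at its first and last points on $\Sigma$. Use the local bound on the two outer pieces and the bound for $\varphi^{-1}$ on the middle one. The same argument applies to $F$. Hence $F$ is bi-Lipschitz, and Theorem~\ref{thm:sphere} is proved. \qed

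\subsection{Regular surfaces}
By \cite[Theorem 1.1]{BK}, a $2$-regular metric space homeomorphic to $\Sp^2$ is quasisymmetric to $\Sp^2$ if and only if it is linearly locally contractible. Every quasisphere in $\Sp^3$ is quasisymmetric to $\Sp^2$. So Theorem~\ref{thm:regular} follows from the equivalence of (b) and (c) in Theorem~\ref{thm:sphere}. \qed

\section{Proof of Theorem \ref{thm:ball}}

A quasiconformal homeomorphism of $\HH$ onto $\X$ is a quasi-isometry \cite[Theorem 3]{GO}. Hyperbolic balls are contractible, so their images show that $\X$ is uniformly contractible. Thus (a) implies (b). The converse is Theorem~\ref{thm:main}.

Gromov hyperbolicity and the quasisymmetry class of the boundary are quasi-isometry invariants of geodesic spaces~\cite{BS}, so (b) implies (c). Conversely, a Gromov hyperbolic domain is roughly starlike \cite[Theorem 3.22]{V4}, that is, visual in the sense of~\cite{BS}. A quasisymmetry between connected spaces is a power quasisymmetry \cite[Chapter 11]{He}. Visual hyperbolic geodesic spaces with power quasisymmetric boundaries are quasi-isometric \cite[Theorems 7.4 and 8.2]{BS}. So (c) implies (b). Uniform contractibility played no part in this paragraph.

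Now let $n=3$. Uniform contractibility implies the filling condition by Lemma~\ref{lem:size}. Assume conversely that $\X$ satisfies the filling condition and is quasi-isometric to $\HH$. Then $\X$ has one end, so $\Sp^3\setminus\X$ is connected. Given $B_k(u,r)$, choose a compact connected polyhedron $K$ with
\[
B_k(u,r)\subset K\subset B_k(u,r+1).
\]
Let $K'$ be the complement of that component of $\Sp^3\setminus K$ which contains $\Sp^3\setminus\X$. This is a compact connected polyhedron in $\X$, and $H_2(K')=0$ by Alexander duality. Since $\partial K'\subset K\subset K'$, we have $\Delta(K')=\Delta(K)$. By Lemma~\ref{lem:size}, $K'\subset B_k(u,R)$ with $R$ depending only on $r$. Open subsets of $\R^3$ have no homology above degree two. Lemma~\ref{lem:hur} now shows that $\X$ is uniformly contractible. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We refer to $n$, $M$ and $R(\cdot)$ as the \emph{data}. By Lemma~\ref{lem:TV}, it suffices to find a homeomorphism $F_*$ of $\HH$ onto $\X$, at bounded distance from $q$, such that $F_*$ and $F_*^{-1}$ are uniformly continuous. All bounds must depend only on the data.

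\subsection{A bounded homotopy equivalence}

\begin{lemma}\label{lem:he}
There are a constant $A$, depending only on the data, and continuous $A$-quasi-isometries $g\colon\HH\to\X$ and $f\colon\X\to\HH$ such that $k(g,q)\le A$. Moreover, there are homotopies $f\circ g\simeq\id$ and $g\circ f\simeq\id$ whose tracks have diameter at most $A$. The images under $f$ of the tracks in $\X$ also have diameter at most $A$.
\end{lemma}

\begin{proof}
Triangulate both spaces by simplices of diameter at most $1$. On the vertices let $g$ be $q$, and let $f$ be a quasi-inverse of $q$. Extend over the skeleta by induction. At each step the boundary of a simplex is mapped into a ball of bounded radius. Both targets are uniformly contractible, so the simplex can be mapped into a concentric ball of bounded radius.

The maps $f\circ g$ and $g\circ f$ are then at bounded distance from the identity. The same induction over the prisms $\sigma\times[0,1]$ gives the homotopies.
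\end{proof}

These maps and homotopies are proper, since closed balls in both spaces are compact.

\subsection{Cells}
Let $L$ be a large integer, to be fixed later. The \emph{depth} $s=s(z)$ of a point $z=(x,y)\in\HH$ is defined by $y=2^{-Ls}$. For $i\in\Z$ and $v\in\Z^{n-1}$ put
\[
w_i=2^{-L(2\lfloor i/2\rfloor-10)},\qquad
\kappa_{i,v}(z)=\Big(\frac{x}{w_i}-v,\ s(z)-i\Big).
\]
Each $\kappa_{i,v}$ is a homeomorphism of $\HH$ onto $\R^n$. We call
\[
Q=\kappa_{i,v}^{-1}\big([-\tfrac12,\tfrac12]^n\big)
\]
a \emph{cell of layer $i$}. We write $\kappa_Q=\kappa_{i,v}$ and $Q(r)=\kappa_Q^{-1}((-r,r)^n)$. The cells cover $\HH$.

In these coordinates we use the maximum norm, and we set
\[
D_i(z,z')=|\kappa_Q(z)-\kappa_Q(z')|=\max\Big\{\frac{|x-x'|}{w_i},\ |s(z)-s(z')|\Big\}.
\]
For even $i$ we have $w_{i+1}=w_i<w_{i-1}$. Hence
\begin{equation}\label{eq:mono}
D_{i\pm1}\le D_i\qquad\text{for even } i .
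\end{equation}
On $Q(6)$ we have $y\le2^{-4L}w_i$. Therefore, for each fixed $T$,
\begin{equation}\label{eq:small}
\sup\{D_i(z,z')\colon z\in Q(6),\ \rho(z,z')\le T\}\longrightarrow0\quad\text{as } L\to\infty,
\end{equation}
uniformly in $Q$.

The similarity $\alpha_Q(z)=w_i\,(z+(v,0))$ is an isometry of $\HH$, and
\begin{equation}\label{eq:model}
\kappa_Q\circ\alpha_Q\,(x,2^{-L\sigma})=(x,\sigma-\sigma_0),
\end{equation}
where $\sigma_0=10$ for even $i$ and $\sigma_0=11$ for odd $i$. So $P=\alpha_Q^{-1}(Q)$ is one of two \emph{model cells}. We write $P(r)=\alpha_Q^{-1}(Q(r))$.

\subsection{An embedding over one cell}

\begin{lemma}\label{lem:chart}
Let $0<\varepsilon<\frac12$, and let $L$ be large enough in terms of $\varepsilon$ and the data. Then for each cell $Q$, of any layer $i$, there is an embedding $G\colon Q(3)\to\X$ such that
\[
D_i(f(G(z)),z)\le\varepsilon\ \text{ on } Q(3),\qquad G(Q(3))\supset f^{-1}\big(Q(\tfrac52)\big).
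\]
\end{lemma}

\begin{proof}
Replacing $f$ by $\alpha_Q^{-1}\circ f$ and $g$ by $g\circ\alpha_Q$, we may work with the model cell $P$. Denote its coordinate map~\eqref{eq:model} by $\kappa$.

Let $(t,\theta)$ be hyperbolic polar coordinates about the point $o=(0,1)$, where $\theta$ is a unit vector in $\R^n$. Let $\theta(x)$ be the direction of the geodesic ray from $o$ to $(x,0)$. The formula
\[
E(x,\sigma-\sigma_0)=\sigma\,\theta(x)
\]
defines an open embedding of $I=(-8,8)^n$ into $\R^n$, independent of $L$. Choose $\varepsilon'>0$ such that
\begin{equation}\label{eq:E}
\xi\in[-4,4]^n,\ \ |\zeta-E(\xi)|<\varepsilon'
\ \Longrightarrow\ \zeta=E(\xi')\ \text{ with }\ |\xi'-\xi|\le\varepsilon/2 .
\end{equation}
Let $\mathscr B$ be the cover given by Lemma~\ref{lem:alpha} for $\varepsilon'$. For each $m$ choose $b_m>0$ so that every Euclidean ball of radius $b_m$, centered within distance $m$ of the origin, lies in a member of $\mathscr B$.

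\smallskip
\emph{Step 1. Radial compression.}
Put $\ell=L\log2$ and assume $\ell\ge A\ge1$. Take numbers $1/\ell\ge a_{20}\ge a_{21}\ge\dots>0$. Let $\tau$ be the piecewise linear homeomorphism of $[0,\infty)$ which has slope $1/\ell$ where $\tau\le20$, and slope $a_m$ where $m\le\tau\le m+1$, for $m\ge20$. Then
\[
\Psi(t,\theta)=\tau(t)\,\theta
\]
is a homeomorphism of $\HH$ onto $\R^n$.

Suppose that $(t,\theta)$ and $(t',\theta')$ are at hyperbolic distance at most $A$. Then $|t-t'|\le A$ and $|\theta-\theta'|\le A'e^{-t}$. Their images under $\Psi$ are thus at Euclidean distance at most
\[
|\tau(t)-\tau(t')|+A'\tau(t)e^{-t}.
\]
This is always at most $A''/\ell$. If $\tau(t)\ge m+1$ with $m\ge20$, it is at most $A''a_m$. Indeed, in that case $\tau(t')\ge m$ and $t\ge1/a_m$, while $\tau(t)e^{-t}\le te^{-t}\le2/t$. Here $A'$ and $A''$ depend only on $A$.

Take $L$ so large that $A''/\ell<b_{21}$, and then take the $a_m$ so small that $A''a_m<b_{m+2}$. Now $\Psi$ maps every set of diameter at most $A$ into a member of $\mathscr B$. By Lemma~\ref{lem:he}, $\Psi\circ f$ is a $\mathscr B$-equivalence, with homotopy inverse $g\circ\Psi^{-1}$. Lemma~\ref{lem:alpha} gives a homeomorphism $h$ of $\X$ onto $\R^n$ with
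\begin{equation}\label{eq:h}
|h-\Psi\circ f|<\varepsilon' .
\end{equation}

\smallskip
\emph{Step 2. Return to the coordinates of the cell.}
At time $t$, the ray from $o$ to $(x,0)$ has horizontal coordinate $x+O(e^{-t})$ and height comparable to $e^{-t}$. This holds uniformly for bounded $x$. Taking $t=\ell\sigma$, we see that for large $L$
\begin{equation}\label{eq:close}
|\kappa\circ\Psi^{-1}\circ E-\id|\le\varepsilon/2\qquad\text{on } I .
\end{equation}
By Brouwer's theorem, the image of $\kappa\circ\Psi^{-1}\circ E$ contains $[-3,3]^n$.

Define $G=h^{-1}\circ E\circ\kappa$ on $P(3)$, and let $z\in P(3)$. By~\eqref{eq:h} and~\eqref{eq:E}, we have $\Psi(f(G(z)))=E(\xi')$ with $|\xi'-\kappa(z)|\le\varepsilon/2$. Then~\eqref{eq:close} gives $|\kappa(f(G(z)))-\kappa(z)|\le\varepsilon$.

Finally, suppose that $f(u)\in P(\frac52)$. Then $\Psi(f(u))=E(\xi)$ for some $\xi$ with $|\xi|<\frac52+\frac\varepsilon2$. By~\eqref{eq:h} and~\eqref{eq:E}, $h(u)=E(\xi')$ with $|\xi'|<3$. Thus $u\in G(P(3))$.
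\end{proof}

\subsection{Finitely many embeddings suffice}
Lemma~\ref{lem:chart} gives no modulus of continuity for $G$. We obtain one by using the same few embeddings for all cells.

Let $u_Q=g(\kappa_Q^{-1}(0))$. Choose a similarity $\beta_Q(u)=2^a(u+b)$, with $a\in\Z$ and $b\in\Z^n$, such that
\[
2^a\le d(u_Q)<2^{a+1},\qquad u_Q\in\beta_Q([0,1)^n).
\]
Call $Q$ and $Q'$ \emph{neighbours} if $Q(1)$ meets $Q'(1)$. For neighbours, $k(u_Q,u_{Q'})$ is bounded in terms of $L$ and the data. The similarities
\begin{equation}\label{eq:trans}
\alpha_Q^{-1}\circ\alpha_{Q'}\qquad\text{and}\qquad\beta_Q^{-1}\circ\beta_{Q'}
\end{equation}
then have ratios $2^j$ with $|j|$ bounded. Their translation parts are bounded and have dyadic coordinates with bounded denominators. So they belong to a finite set which depends only on $L$ and the data.

\begin{lemma}\label{lem:finite}
Let $0<\varepsilon_0<\frac12$, and let $L$ be large enough in terms of $\varepsilon_0$ and the data. Then there are embeddings $G_Q\colon Q(3)\to\X$ such that
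\begin{equation}\label{eq:chart}
D_i(f(G_Q(z)),z)\le\varepsilon_0\ \text{ on } Q(3),\qquad G_Q(Q(3))\supset f^{-1}(Q(2)),
\end{equation}
where $i$ is the layer of $Q$. Moreover, the maps $\beta_Q^{-1}\circ G_Q\circ\alpha_Q$ belong to a finite set which depends only on $\varepsilon_0$, $L$ and the data.
\end{lemma}

\begin{proof}
Take $L$ so large that Lemma~\ref{lem:chart} holds with $\varepsilon=\varepsilon_0/2$, and that the supremum in~\eqref{eq:small} is at most $\varepsilon_0/2$ for $T=2A+1$.

Fix a model cell $P$. Consider all cells $Q$ with this model, for all pairs $(\X,q)$ with the given data. Put
\[
\X_Q=\beta_Q^{-1}(\X),\qquad f_Q=\alpha_Q^{-1}\circ f\circ\beta_Q,
\]
\[
\Gamma_Q=\big\{(u,f_Q(u))\colon u\in\X_Q,\ f_Q(u)\in\overline{P(5)}\big\}.
\]
Each $f_Q$ is an $A$-quasi-isometry. The points $u$ occurring in $\Gamma_Q$ are at bounded quasihyperbolic distance from $\beta_Q^{-1}(u_Q)$. By~\eqref{eq:j} they satisfy $|u|\le1/c$ and $\dist(u,\partial\X_Q)\ge c$, where $c\in(0,1)$ depends only on $L$ and the data.

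Thus the compact sets $\Gamma_Q$ lie in one compact subset of $\R^n\times\HH$. We give this product the maximum of the Euclidean and hyperbolic distances. The sets $\Gamma_Q$ then fall into finitely many classes, each of diameter less than $c/2$ in the Hausdorff metric.

Let $Q$ and $Q'$ be in the same class. We claim that
\begin{equation}\label{eq:compare}
u\in\X_Q,\ \ f_Q(u)\in P(5)\ \Longrightarrow\ u\in\X_{Q'},\ \ \rho(f_Q(u),f_{Q'}(u))\le2A+1 .
\end{equation}
Indeed, some point $(u',f_{Q'}(u'))\in\Gamma_{Q'}$ is within $c/2$ of $(u,f_Q(u))$. Hence $u\in\X_{Q'}$, and its quasihyperbolic distance from $u'$ in $\X_{Q'}$ is at most $1$. So $\rho(f_{Q'}(u),f_{Q'}(u'))\le2A$, and the claim follows.

In each class select one cell $Q$. Let $G\colon P(3)\to\X_Q$ be its embedding from Lemma~\ref{lem:chart}, normalized by $\alpha_Q$ and $\beta_Q$. For every $Q'$ in the class put $G_{Q'}=\beta_{Q'}\circ G\circ\alpha_{Q'}^{-1}$. By~\eqref{eq:compare} with $u=G(z)$, the map $G$ takes values in $\X_{Q'}$ and the first part of~\eqref{eq:chart} holds. If $f_{Q'}(u)\in P(2)$, then~\eqref{eq:compare} with $Q$ and $Q'$ interchanged gives $f_Q(u)\in P(\frac52)$. Hence $u\in G(P(3))$, which is the second part.
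\end{proof}

\subsection{Gluing}
Colour the cell with indices $(i,v)$ by the residue of $(i,v)$ modulo $2$. Number the $N=2^n$ colours so that the even layers receive the colours $1,\dots,N/2$. For distinct cells of the same colour the sets $Q(1)$ are disjoint. For $0\le m\le N$ put $r_m=\frac9{10}-\frac{3m}{10N}$ and
\[
W_m=\bigcup_{\text{colour}(Q)\le m}Q(r_m),\qquad
W_m'=\bigcup_{\text{colour}(Q)\le m}Q(r_{m+1})\quad(m<N).
\]
Thus $W_0=\emptyset$ and $W_N=\HH$.

\subsubsection{Choice of the constants}
To a cell $Q$ of colour $m+1$ we attach an open set and a compact subset of it,
\[
U_Q=\kappa_Q\big(W_m\cap Q(1)\big),\qquad K_Q=\overline{\kappa_Q\big(W_m'\cap Q(r_m)\big)} .
\]
Only finitely many pairs $(U_Q,K_Q)$ occur, and \emph{they do not depend on $L$}. To see this, note that the cells in the layer of $Q$ appear in the coordinates $\kappa_Q$ as integer translates of one cube. If that layer is even, no other layer contributes. If it is odd, then all cells of the two adjacent layers have colour at most $m$, so these layers contribute full horizontal slabs.

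Put $\varepsilon_N=1/(100N)$. For $m=N-1,\dots,0$ choose $0<\varepsilon_m\le\varepsilon_{m+1}/2$ so that
\[
2\varepsilon_m\le\delta(U_Q,K_Q,\varepsilon_{m+1}/2)\qquad\text{for all $Q$ of colour } m+1 .
\]
Here $\delta$ comes from Lemma~\ref{lem:EK}, stated for the maximum norm. These numbers depend only on $n$. We now fix $L$ and the embeddings $G_Q$ by Lemma~\ref{lem:finite}. In Lemma~\ref{lem:EK} we also fix one choice of $\hat e$ for each $(U,K,\varepsilon,e)$.

\subsubsection{The induction}
Call a layer \emph{active at stage $m$} if it is odd or if $m\le N/2$. We construct embeddings $F_m\colon W_m\to\X$ with two properties.
\begin{enumerate}
\item[(I)] If $z\in W_m$, the layer $i$ is active at stage $m$, and $|s(z)-i|\le1$, then $D_i(f(F_m(z)),z)\le\varepsilon_m$.
\item[(II)] For the cells $Q$ of colour at most $m$, the restrictions of $\beta_Q^{-1}\circ F_m\circ\alpha_Q$ to $P(r_m)$ belong to a finite set which depends only on the data.
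\end{enumerate}
Every real number is within distance $1$ of an odd integer. So (I) implies
\begin{equation}\label{eq:depth}
|s(f(F_m(z)))-s(z)|\le\varepsilon_m\qquad\text{on } W_m .
\end{equation}

Start with the empty map $F_0$, and suppose that $F_m$ has been constructed. Let $Q$ be a cell of colour $m+1$ and layer $i$. This layer is active at stages $m$ and $m+1$. For $z\in W_m\cap Q(1)$, property (I) gives $f(F_m(z))\in Q(2)$. By~\eqref{eq:chart}, the embedding
\[
e_Q=\kappa_Q\circ G_Q^{-1}\circ F_m\circ\kappa_Q^{-1}\colon U_Q\to\R^n
\]
is well defined, and $|e_Q-\id|\le\varepsilon_m+\varepsilon_0\le2\varepsilon_m$. Lemma~\ref{lem:EK} gives a homeomorphism $\hat e_Q$ which equals $e_Q$ on $K_Q$ and satisfies $|\hat e_Q-\id|\le\varepsilon_{m+1}/2$. Put
\[
\Phi_Q=G_Q\circ\kappa_Q^{-1}\circ\hat e_Q\circ\kappa_Q\qquad\text{on } Q(1).
\]
This embedding agrees with $F_m$ on $W_m'\cap Q(r_m)$, and
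\begin{equation}\label{eq:Phi}
D_i(f(\Phi_Q(z)),z)\le\varepsilon_0+\varepsilon_{m+1}/2\le\varepsilon_{m+1}.
\end{equation}
We may therefore define a continuous map on $W_{m+1}$ by
\[
F_{m+1}=\begin{cases}F_m&\text{on } W_m',\\
\Phi_Q&\text{on } Q(r_{m+1}),\ \text{ for each $Q$ of colour } m+1 .\end{cases}
\]

\emph{Property {\rm (I)}.} On $W_m'$ it is inherited from stage $m$. Let $z\in Q(r_{m+1})$, with $Q$ and $i$ as above. Let $i'$ be active at stage $m+1$, with $|s(z)-i'|\le1$. Then $|i-i'|\le1$. If $i$ is odd, only odd layers are active, so $i'=i$. If $i$ is even, then $D_{i'}\le D_i$ by~\eqref{eq:mono}. In both cases (I) follows from~\eqref{eq:Phi}.

\emph{Injectivity.} Suppose that $F_{m+1}(z)=F_{m+1}(z')$. Since $F_m$ is injective, we may assume that $z\in Q(r_{m+1})$, with $Q$ and $i$ as above. By~\eqref{eq:depth} at stage $m+1$, we have $|s(z)-s(z')|\le2\varepsilon_{m+1}$, so $|s(z')-i|\le1$. Now (I), applied to both points, gives
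\[
D_i(z,z')\le2\varepsilon_{m+1}<r_m-r_{m+1}.
\]
Thus $z'\in Q(r_m)$. On $W_{m+1}\cap Q(r_m)$ the map $F_{m+1}$ coincides with the embedding $\Phi_Q$, so $z=z'$. By invariance of domain, $F_{m+1}$ is an embedding.

\emph{Property {\rm (II)}.} For cells of colour at most $m$ it is inherited. Let $Q$ have colour $m+1$. The set $W_m\cap Q(1)$ is covered by the sets $Q'(r_m)$, where $Q'$ runs through the neighbours of $Q$ of colour at most $m$. The number of neighbours is bounded, and the similarities~\eqref{eq:trans} form a finite set. By (II) at stage $m$, there are only finitely many possibilities for the map $\beta_Q^{-1}\circ F_m\circ\alpha_Q$ on $\alpha_Q^{-1}(W_m\cap Q(1))$. By Lemma~\ref{lem:finite}, there are then only finitely many possibilities for $e_Q$. The same follows for $\hat e_Q$, and for $\beta_Q^{-1}\circ\Phi_Q\circ\alpha_Q$. This completes the induction.

\subsection{Completion of the proof}
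Put $F_*=F_N$, an embedding of $\HH$ into $\X$. From now on all constants depend only on the data.

Given $z=(x,y)$, choose an odd $i$ with $|s(z)-i|\le1$. Then $w_i\le2^{12L}y$, and $D_i(f(F_*(z)),z)\le1$ by (I). Hence $\rho(f(F_*(z)),z)\le C$. By Lemma~\ref{lem:he},
\begin{equation}\label{eq:near}
k(F_*(z),q(z))\le C .
\end{equation}
In particular $F_*$ is proper. Its image is therefore both open and closed in $\X$, so $F_*$ is a homeomorphism onto $\X$.

It remains to prove uniform continuity. Since $r_N=\frac35$, property (II) says that the maps
\[
\widetilde F_Q=\beta_Q^{-1}\circ F_*\circ\alpha_Q\colon\ P(\tfrac35)\to\X_Q
\]
form a finite family. On the compact set $P^*=\overline{P(\frac{11}{20})}$ they have a common modulus of continuity, and so do their inverses. By invariance of domain, there is also $c>0$ such that $\widetilde F_Q(P^*)$ contains the Euclidean $c$-neighbourhood of $\widetilde F_Q(P)$.

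By~\eqref{eq:near} and~\eqref{eq:j}, the distance to $\partial\X_Q$ lies between two positive constants on $\widetilde F_Q(P^*)$. Small quasihyperbolic distances from points of this set are thus comparable to Euclidean ones. The cells cover $\HH$, and $\alpha_Q$, $\beta_Q$ are quasihyperbolic isometries. It follows that $F_*$ and $F_*^{-1}$ are uniformly continuous in the quasihyperbolic metrics.

Lemma~\ref{lem:TV} now gives a bi-Lipschitz homeomorphism $F\colon(\HH,\rho)\to(\X,k)$ with $k(F,F_*)\le1$. Both metrics are conformal to the Euclidean metric, so $F$ has bounded linear dilatation and is quasiconformal. Together with~\eqref{eq:near}, this proves Theorem~\ref{thm:main}. \qed

\end{document}
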